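\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,fullpage}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\eps{\varepsilon}

\title{Dimension-free Schauder estimates for the Monge-Amp\`ere equation and optimal transport in Wiener space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The optimal transport potential between two log-H\"older perturbations of a Gaussian measure is shown to have a H\"older continuous Hessian, with global bounds that do not depend on the dimension. The perturbations need not be small or convex. This gives a Schauder theorem for the Monge-Ampère equation in Wiener space.
\end{abstract}

\maketitle

\section{Introduction}

Fix a non-degenerate centered Gaussian measure $\gamma$ in a separable Banach space $X$. Write $H$ for its Cameron-Martin space and $\mathcal L={\rm div}_\gamma\nabla_H$ for the Ornstein-Uhlenbeck operator. Cerrai and Lunardi \cite{CL} showed that the resolvent of $\mathcal L$ gains two derivatives in the H\"older scale defined by the seminorms
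$$[F]_\alpha:=\sup_{x\in X,\ h\in H\setminus\{0\}}\frac{\|F(x+h)-F(x)\|}{\|h\|_H^\alpha},\qquad 0<\alpha<1 .$$
The basic fully nonlinear equation in this setting is the Monge-Amp\`ere equation
\begin{equation}\label{MAW}
\mathcal L\varphi+\log{\det}_2(I+D^2_H\varphi)-\tfrac12\|\nabla_H\varphi\|_H^2=g(x+\nabla_H\varphi)-f(x),
\end{equation}
where $\det_2$ is the Carleman-Fredholm determinant. It expresses that $T(x)=x+\nabla_H\varphi(x)$ carries $e^{-f}\gamma$ to $e^{-g}\gamma$, and its linearization at zero is $\mathcal L\varphi=g-f$. The optimal map $T$ was constructed by Feyel and \"Ust\"unel \cite{FU}, and its Sobolev regularity was studied in \cite{BK,FN}.

We prove that the Schauder theorem holds for \eqref{MAW}, for data of any size. If $f$, $g$ are bounded, $e^{-f}\gamma$, $e^{-g}\gamma$ are probability measures and $[f]_\alpha,[g]_\alpha\le M$, then the transport potential solves \eqref{MAW} almost everywhere. It has a version which is twice differentiable along $H$ at every point, and
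\begin{equation}\label{main}
\|\nabla_H\varphi\|_\infty+\|D^2_H\varphi\|_\infty+[D^2_H\varphi]_\alpha\le CM,\qquad I+D^2_H\varphi\ge C^{-1}I,
\end{equation}
with $C=C(\alpha,M)$ nondecreasing in $M$ (Theorem \ref{Th:Wiener}). As in \cite{CL}, Hessians are measured in the operator norm.

The substance of this result is an estimate in $\R^n$. The convex function $\Phi$ whose gradient carries $e^{-V}dx$ to $e^{-W}dy$ solves
\begin{equation}\label{MA}
\log\det D^2\Phi=W(\nabla\Phi)-V .
\end{equation}
For H\"older data, Caffarelli's theory \cite{Ca90} gives local $C^{2+\alpha}$ bounds that depend on $n$. We show that if each of $V$, $W$ is the sum of a H\"older function and a uniformly convex function with bounded Hessian, then
$$C^{-1}I\le D^2\Phi(x)\le CI,\qquad \|D^2\Phi(x)-D^2\Phi(x')\|\le C|x-x'|^\alpha,\qquad x,x'\in\R^n,$$
with $C$ independent of $n$ (Theorem \ref{Th:Rn}). The main step is a dimension-free estimate of Calabi and Evans-Krylov type (Theorem \ref{Th:apriori}). In its simplest form it says that every $\Phi\in C^2(\R^n)$ with $\Lambda^{-1}I\le D^2\Phi\le\Lambda I$ satisfies
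\begin{equation}\label{EK}
[D^2\Phi]_\alpha\le C(\alpha,\Lambda)\,[\log\det D^2\Phi]_\alpha .
\end{equation}

Most dimension-free results on \eqref{MA} concern the size of $D^2\Phi$, beginning with Caffarelli's contraction theorem \cite{Ca00}. For log-Lipschitz perturbations of the Gaussian measure such a bound was conjectured in \cite{FMS} and recently proved by Gw\'o\'zd\'z \cite{Gw}. Here we assume less on the data, and we also control the oscillation of $D^2\Phi$, with the optimal exponent. Section \ref{biblio} contains a closer comparison with the literature.

There is no representation formula for \eqref{MA}, and the usual tools of the nonlinear theory (Harnack inequalities, coverings, John's lemma) depend on $n$. We use only the maximum principle, applied to divided differences of $\Phi$ at collinear points that are free to slide along their line. Three points bound $D^2\Phi$, and four points bound its oscillation. With four points, two of the values of $\Phi$ have a negative coefficient, so that the concavity of $\log\det$ is not enough. We replace it by a determinant inequality which, together with an affine invariant choice of the auxiliary function, eliminates all directions transversal to the line. What remains is a computation in one variable.

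\section{Notation and preliminaries}

For Gaussian measures and the Sobolev spaces $W^{k,2}(X,\gamma)$ we refer to \cite{Bo}. We recall that $\mathcal L$ is bounded from $W^{2,2}(X,\gamma)$ to $L^2(X,\gamma)$. The derivatives $\nabla_Hu(x)$, $D^2_Hu(x)$ are the Fr\'echet derivatives at $0$ of $H\ni h\mapsto u(x+h)$. For a symmetric Hilbert-Schmidt operator $A$ with $I+A>0$, $\log\det_2(I+A):={\rm Tr}\,(\log(I+A)-A)$.

In $\R^n$ we denote by $|\cdot|$ the Euclidean norm and by $\|A\|$ the operator norm, and we set $A[h]:=\langle Ah,h\rangle$. The seminorm $[\,\cdot\,]_\alpha$ is the usual one, and $[\,\cdot\,]_{\alpha,1}$ is defined in the same way using only increments of length at most $1$. The latter is finite for Lipschitz functions.

A \emph{Dini modulus} is a continuous, concave, nondecreasing function $\omega$ on $[0,+\infty)$, of class $C^1$ in $(0,+\infty)$, with $\omega(0)=0$, $\omega(1)=1$ and $\int_0^1\omega(r)\,dr/r<+\infty$. By concavity,
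$$r\omega'(r)\le\omega(r),\qquad \min\{r,1\}\le\omega(r)\le\max\{r,1\},\qquad \omega(Lr)\le L\omega(r)\ \text{ for }L\ge1 .$$
We say that $f$ \emph{has modulus} $M\omega$ if $|f(x)-f(x')|\le M\omega(|x-x'|)$ for all $x,x'$. If $[f]_{\alpha,1}\le M$, then $f$ has modulus $2M\omega$ with $\omega(r)=(r+r^\alpha)/2$.

We use two known facts about optimal transport. If $\mu$, $\nu$ are absolutely continuous probability measures in $\R^n$, there is a convex function $\Phi$, the \emph{Brenier potential}, with $(\nabla\Phi)_\#\mu=\nu$. Its gradient is unique $\mu$-a.e., and its Legendre transform $\Phi^*$ is the Brenier potential from $\nu$ to $\mu$ (\cite{Br,Mc}). Moreover, let $\mu=e^{-V}dx$ and $\nu=1_Ye^{-W}dy$, where $Y$ is open and convex and $V,W:\R^n\to\R$ are locally H\"older continuous. Then $\Phi\in C^2(\R^n)$ and $\nabla\Phi$ is a diffeomorphism onto $Y$ (\cite[Theorem 1]{CF}). In this case \eqref{MA} holds at every point. No quantitative form of this regularity theorem will be needed.

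\begin{Lemma}\label{Le:stab}
Let $\mu_k\to\mu$, $\nu_k\to\nu$ weakly, all these probability measures being absolutely continuous, and let $\mu$ have a positive density. Assume that the Brenier potentials $\Phi_k$ from $\mu_k$ to $\nu_k$ are of class $C^2$ in $\R^n$, with $\Phi_k(0)=0$ and $D^2\Phi_k\le\Lambda I$. Then they converge in $C^1_{loc}$ to a Brenier potential from $\mu$ to $\nu$.
\end{Lemma}
\begin{proof}
The sequence $\nabla\Phi_k(0)$ is bounded. Otherwise the images of the unit ball would escape to infinity along a subsequence, contradicting the tightness of $(\nu_k)$. So $(\Phi_k)$ is relatively compact in $C^1_{loc}$. Every limit point is convex and its gradient carries $\mu$ to $\nu$, and we conclude by uniqueness.
\end{proof}

The lemma will be applied to mollifications of continuous potentials $V$, $W$. For standard mollifiers $\rho_k$, Jensen's inequality gives $e^{-V*\rho_k}\le e^{-V}*\rho_k$, so that $e^{-V*\rho_k}\to e^{-V}$ in $L^1$. Normalizing constants will be included in the potentials.

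Finally we fix the notation for divided differences. Let $t_1<t_2<t_3<t_4$ and $d_{ij}:=t_j-t_i$. For $\{i,j,k\}=\{1,2,3\}$ set
$$a_i:=\frac1{(t_i-t_j)(t_i-t_k)},\qquad s_i:=\frac1{t_i-t_j}+\frac1{t_i-t_k}.$$
Define $b_i$, $s_i'$ by the same formulae for $\{i,j,k\}=\{2,3,4\}$, and put $a_4=s_4=b_1=s_1'=0$. Then $\sum a_i=\sum a_it_i=0$, $\sum a_it_i^2=1$, and the same holds for the $b_i$. Given $\Phi_1,\dots,\Phi_4\in C^2(\R^n)$, $x\in\R^n$ and $h\neq0$, we set
$$x_i:=x+t_ih,\qquad y_i:=\nabla\Phi_i(x_i),\qquad A_i:=D^2\Phi_i(x_i),\qquad w_i:=A_i[h],$$
$$P:=2\sum_ia_i\Phi_i(x_i),\qquad Q:=2\sum_ib_i\Phi_i(x_i),$$
and $p:=\log P$, $q:=\log Q$ where $P$, $Q$ are positive. When all the $\Phi_i$ are equal to one function $\Phi$ we write $P^0$, $Q^0$. Each of these is a value taken by $D^2\Phi[h]$ on the corresponding segment. Subscripts attached to $P,Q,p,q$, and later to $Z,\chi,\sigma$, denote partial derivatives with respect to the $t_i$.

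\begin{Lemma}
We have
\begin{equation}\label{dd1}
P_{ii}+2s_iP_i=2a_i(w_i-P),\qquad Q_{ii}+2s_i'Q_i=2b_i(w_i-Q),
\end{equation}
\begin{equation}\label{dd2}
d_{24}Q_{24}=Q_4-Q_2,\qquad P+d_{1j}P_j=Q-d_{j4}Q_j\quad(j=2,3).
\end{equation}
\end{Lemma}
\begin{proof}
For $i\le3$, the function $P/a_i-2\Phi_i(x_i)$ is affine in $t_i$. Differentiating it twice gives \eqref{dd1} for $P$, and $Q$ is treated in the same way. Let $\Delta_{ij}:=2(\Phi_j(x_j)-\Phi_i(x_i))/d_{ij}$. Then $d_{24}Q=\Delta_{34}-\Delta_{23}$ has zero mixed derivative in $t_2$, $t_4$. If $\{j,k\}=\{2,3\}$, then $d_{1j}P+d_{j4}Q=\Delta_{k4}-\Delta_{1k}$ does not depend on $t_j$. These two facts give \eqref{dd2}.
\end{proof}

\section{Uniform bounds for the Hessian}

\begin{Proposition}\label{Pr:C11}
Let $e^{-V}$, $e^{-W}$ be probability densities in $\R^n$, with $V=V_0+f$, $W=W_0+g$. Assume that $V_0,W_0\in C^2(\R^n)$, $D^2V_0\le I\le D^2W_0$, and that $f$, $g$ have modulus $M\omega$, where $M>0$ and $\omega$ is a Dini modulus. Then the Brenier map $\nabla\Phi$ is $\Lambda$-Lipschitz, with
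$$\log\Lambda=\frac M2+2D+2(e^{2D}-1)\int_0^1\frac{\omega(r)}r\,dr,\qquad D:=1024\,M(1+M)^2 .$$
\end{Proposition}
\begin{proof}
By Lemma \ref{Le:stab} we may assume that $V$, $W$ are smooth and that the target measure is restricted to the ball of center $0$ and radius $N$. Then $\Phi$ is $C^2$, $N$-Lipschitz and coercive, and we normalize it by $\min\Phi=0$. The function
$$m(r):=(e^{2D}-1)\,\omega\Big(\frac r{1+r^2}\Big)$$
satisfies $1+m\le e^{2D}$, $rm'\ge-m$ and $\int_0^\infty m\,dr/r\le2(e^{2D}-1)\int_0^1\omega\,dr/r$. We use three points, with $|h|=1$, $d:=d_{13}$, and
$$\Phi_1=\Phi_3=\Phi,\qquad\Phi_2=(1+\eps^2)\Phi+\eps .$$
Where $P>0$ we set
$$Z:=\log P-\int_{Pd}^\infty\frac{m(r)}r\,dr .$$
It is enough to prove that $Z\le z_0:=M/2+2D$ for all small $\eps>0$. Indeed, letting $\eps\to0$ and then $d\to0$ gives $D^2\Phi\le\Lambda I$.

Assume that $\sup Z>z_0$. We have
$$P=P^0-\frac{2(\eps^2\Phi(x_2)+\eps)}{d_{12}d_{23}},\qquad P^0\le\frac{4N}d .$$
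Therefore, on the set $\{Z\ge z_0\}$,
\begin{equation}\label{comp3}
P\ge e^{z_0},\qquad d\le Pd\le4N,\qquad\eps^2\Phi(x_2)+\eps\le2N\min\{d_{12},d_{23}\}.
\end{equation}
After the normalization $t_2=0$ this set is compact, so $Z$ attains its maximum. We work at a maximum point, and write $\rho:=Pd$, $m:=m(\rho)$, $k:=m/(1+m)$.

\smallskip
\emph{Variations of the $t_i$.} The equations $Z_i=0$ read $p_1=k/d$, $p_2=0$, $p_3=-k/d$. From $Z_{22}\le0$ we get $P_{22}\le0$, hence $w_2\ge P$ by \eqref{dd1}. For $i=1,3$,
$$0\ge Z_{ii}=(1+m)p_{ii}-\frac m{d^2}+\rho\, m'(\rho)\frac{(1-k)^2}{d^2},$$
so that $p_{ii}\le(k+k(1-k)^2)/d^2$. Since $s_ip_i=-ka_i-k/d^2$, formula \eqref{dd1} gives
$$2a_i\Big(\frac{w_i}P-1\Big)=p_{ii}+p_i^2+2s_ip_i\le-2ka_i+\frac k{d^2}\big((1-k)^2+k-1\big)\le-2ka_i .$$
Thus
\begin{equation}\label{gain3}
w_1,\,w_3\le(1-k)P\le(1-k)w_2 .
\end{equation}

\emph{Variations of $x$ and $h$.} For fixed $t_i$, the pair $(x,h)$ maximizes $P$. Differentiating in $x$ we get $\sum a_iy_i=0$, that is $y_i=y_0+t_iv$ for some $y_0,v\in\R^n$. The gradient of $P$ with respect to $h$ is $2v$, and it is parallel to $h$. So $v=\lambda h$. As the $a_i$ are homogeneous of degree $-2$, we have $2\lambda=2P+\sum t_iP_i=(2-k)P$. In particular,
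$$P/2\le\lambda\le P,\qquad\lambda\ge(1-k)P\ge e^{M/2}\ge\sqrt{1+M}.$$
Let $\beta:=d_{12}/d$. The second order condition in $x$ is $\bar A:=(1-\beta)A_1+\beta A_3\le A_2$. So all the eigenvalues of $A_2^{-1}\bar A$ lie in $(0,1]$, and by \eqref{gain3} the smallest one is at most $1-k$. Since $\log\det$ is concave,
\begin{equation}\label{det3}
(1-\beta)\log\det A_1+\beta\log\det A_3-\log\det A_2\le\log(1-k)=-\log(1+m).
\end{equation}

\emph{Use of the equation.} By \eqref{MA}, $\log\det A_i=W(y_i)-V(x_i)+O(\eps^2)$, with a constant depending only on $n$, $N$, $W$. Set $J_V:=(1-\beta)V(x_1)+\beta V(x_3)-V(x_2)$, and define $J_W$ in the same way with the points $y_i$. Then \eqref{det3} yields
\begin{equation}\label{J}
\log(1+m)\le J_V-J_W+O(\eps^2).
\end{equation}
Let $\xi:=2\beta(1-\beta)\lambda d\le\rho$ and $L:=16(1+M)$. By the assumptions and the concavity of $\omega$,
$$J_V-J_W\le2M\omega(\xi)-\tfrac12\beta(1-\beta)(\lambda^2-1)d^2\le2M\Big(\omega(\xi)-\frac{\xi\rho}L\Big).$$
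If the last expression is positive, then either $\xi\le1$ and $\xi\le L/\rho$, or $\xi>1$ and $\rho\le L$. In both cases $\xi\le L^2\min\{\rho,1/\rho\}\le2L^2u$, where $u:=\rho/(1+\rho^2)$. Hence $J_V-J_W\le4ML^2\omega(u)=D\omega(u)$ in any case. On the other hand, $\log(1+m)\ge2D\omega(u)$, because the logarithm is concave and $\omega(u)\le1$. So \eqref{J} gives $Du\le D\omega(u)\le O(\eps^2)$. By \eqref{comp3}, $\eps/N\le\rho\le4N$, and we have a contradiction for small $\eps$.
\end{proof}

In the Gaussian case we shall also need a bound for the increments of the potential, in an arbitrary norm.

\begin{Lemma}\label{Le:C0}
In Proposition \ref{Pr:C11} let $V_0=W_0=|\cdot|^2/2$, and let $f$, $g$ have modulus $M\omega$ with respect to some norm $|\cdot|_*$ in $\R^n$. Then $\varphi:=\Phi-|\cdot|^2/2$ satisfies
$$|\varphi(x+z)-\varphi(x)|\le2M\int_0^{|z|_*}\frac{\omega(r)}r\,dr,\qquad x,z\in\R^n .$$
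\end{Lemma}
\begin{proof}
All norms in $\R^n$ are equivalent, so Proposition \ref{Pr:C11} applies to $\Phi$ and $\Phi^*$, with a different $M$. By Lemma \ref{Le:stab} we may assume that $f$, $g$ are smooth and Lipschitz continuous. Then $D^2\Phi$ and its inverse are continuous and bounded. Fix $z$ and $\delta>0$, and consider
$$U(x,s):=\varphi(x+sz)-\varphi(x)-2M\int_0^{s|z|_*}\frac{\omega(r)}r\,dr-s(\delta+\eps|x|^2),\qquad x\in\R^n,\ 0\le s\le1 .$$
In this proof $C$ is any constant independent of $\eps$, $x$, $s$. Since $U\le s(C+C|x|-\eps|x|^2)$, if $\sup U>0$ then the supremum is attained at a point with $s>0$. Set $x':=x+sz$, $y:=\nabla\Phi(x)$, $y':=\nabla\Phi(x')$. At that point,
$$y'=y+sz+2\eps sx,\qquad D^2\Phi(x')\le D^2\Phi(x)+2\eps sI,$$
$$s\langle z,\nabla\varphi(x')\rangle\ge2M\omega(s|z|_*)+s(\delta+\eps|x|^2).$$
We subtract the equations \eqref{MA} at $x'$ and at $x$, and use $\langle x,y\rangle\ge\langle x,\nabla\Phi(0)\rangle$. This gives
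\begin{align*}
C\eps s&\ge s\langle z,\nabla\varphi(x')\rangle+2\eps s\langle x,y\rangle+2\eps^2s^2|x|^2+g(y')-g(y)-f(x')+f(x)\\
&\ge s(\delta+\eps|x|^2-C\eps|x|).
\end{align*}
Hence $\delta\le C\eps$. So $U\le0$ for small $\eps$. Now let $\eps\to0$ and then $\delta\to0$.
\end{proof}

\section{Dimension-free Schauder type theorems}

The following inequality takes the place of the concavity of $\log\det$.

\begin{Lemma}\label{Le:det}
Let $t_1<t_2<t_3<t_4$, and let $c_1,c_3>0>c_2,c_4$ satisfy $\sum c_i=\sum c_it_i=0$, $\sum c_it_i^2\le0$. Let $S_1,\dots,S_4$ be positive definite symmetric operators in a Euclidean space $E$, such that
$$\sum_ic_iS_i[u+t_iv]\le0,\qquad u,v\in E .$$
Then $\sum_ic_i\log\det S_i\le0$.
\end{Lemma}
\begin{proof}
Let $B$ be the linear map $(u+t_2v,u+t_4v)\mapsto(u+t_1v,u+t_3v)$ in the complexification of $E\times E$, and set
$$G(z):={\rm diag}\big(c_1^{1/2}S_1^{z/2},\,c_3^{1/2}S_3^{z/2}\big)\,B\ {\rm diag}\big(|c_2|^{-1/2}S_2^{-z/2},\,|c_4|^{-1/2}S_4^{-z/2}\big),\qquad z\in\mathbb C .$$
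The function $G$ is entire, and its norm depends only on ${\rm Re}\,z$. The assumption on the $S_i$ means that $\|G(1)\|\le1$. Since $\sum c_i|u+t_iv|^2=|v|^2\sum c_it_i^2\le0$, also $\|G(0)\|\le1$. By the three lines theorem $\|G(s)\|\le1$ for $0\le s\le1$. Taking $v=0$, we get $\sum c_iS_i^s\le0$ for such $s$, with equality at $s=0$. Hence $\sum c_i\log S_i\le0$, and we take the trace.
\end{proof}

We now define the auxiliary function of four points. Fix $\alpha\in(0,1)$, $K>0$, $\delta\in(0,1)$, and set $\theta:=(1-\alpha)/3$, $d:=d_{14}$,
$$\chi:=(1-\theta)\log d-\theta\log d_{13}-\theta\log d_{24},\qquad\sigma:=\frac\alpha2\,q+\chi,\qquad\psi(\sigma):=\delta\log\Big(1+\frac{Ke^\sigma}\delta\Big),$$
\begin{equation}\label{Z}
Z(x,h,t):=p-q-\psi(\sigma).
\end{equation}
Replacing $(h,t)$ by $(h/r,rt)$, $r>0$, divides $P$ and $Q$ by $r^2$ and adds $\alpha\log r$ to $\chi$. Therefore $Z$ depends only on the four points $x_i$, and not on the parametrization of their line. We write $\eta:=\psi'(\sigma)$. Then
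\begin{equation}\label{psi}
\eta=Ke^\sigma e^{-\psi/\delta},\qquad0<\eta\le\min\{\delta,\psi\},\qquad0\le\psi''\le\eta,\qquad\psi\le Ke^\sigma .
\end{equation}
The derivative of $Z$ with respect to the value $\Phi_i(x_i)$ is $2c_i$, where
$$c_i:=\frac{a_i}P-\lambda\frac{b_i}Q,\qquad\lambda:=1+\frac{\alpha\eta}2 .$$

The next lemma is the core of the paper.

\begin{Lemma}\label{Le:key}
For every $\alpha\in(0,1)$ and $\Lambda\ge1$ there are $\delta,c>0$, depending only on $\alpha$ and $\Lambda$, with the following property. Let $K>0$, and let $\Phi_1,\dots,\Phi_4\in C^2(\R^n)$ have positive definite Hessians, with $\Phi_1=\Phi_3$. Assume that $Z$ has a local maximum at $(x,h,t)$, and that $Z\ge0$, $\Lambda^{-1}\le Q\le P\le\Lambda$ at this point. Then
\begin{equation}\label{balance}
\sum_ic_i=0,\qquad\sum_ic_ix_i=0,\qquad\sum_ic_iy_i=0,
\end{equation}
\begin{equation}\label{key}
\sum_ic_i\log\det A_i\le-c\,\eta\sum_i|c_i| .
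\end{equation}
\end{Lemma}
\begin{proof}
The constants $C$ below depend only on $\Lambda$. We take $\delta$, and hence $\eta$, small in terms of $\alpha$ and $\Lambda$.

Set $e_i:=a_i-b_i$. Then $e_1,e_3>0>e_2,e_4$, and $\sum e_iF(t_i)$ is $-d$ times the third divided difference of $F$. For $F\in C^3$ it equals $-dF'''(\xi)/6$, for some $\xi\in[t_1,t_4]$. Moreover $a_i=e_id_{i4}/d$ and $-b_i=e_id_{1i}/d$. Therefore
$$c_i=e_i\ell_i,\qquad a_i-\lambda b_i=e_im_i,$$
where $\ell_i=\ell(t_i)$, $m_i=m(t_i)$, and $\ell$, $m$ are the increasing affine functions with
$$\ell_1=1/P,\quad\ell_4=\lambda/Q,\qquad m_1=1,\quad m_4=\lambda .$$
In particular $\Lambda^{-1}\le\ell_i\le2\Lambda$. The $c_i$ satisfy the assumptions of Lemma \ref{Le:det}, because $\sum c_it_i^2=\ell_1-\ell_4<0$. The first order conditions in $x$ and $h$ are
\begin{equation}\label{first}
\sum_ic_iy_i=0,\qquad\sum_ic_it_iy_i=0,
\end{equation}
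and \eqref{balance} follows.

\smallskip
\emph{Step 1: first derivatives in the $t_i$.} Define
$$(r_i,\bar a_i,\bar s_i,\zeta_i):=\begin{cases}(d_{13},\,a_i,\,s_i,\,-\lambda q_i),&i=1,3,\\ (d_{24},\,b_i,\,s_i',\,-p_i),&i=2,4.\end{cases}$$
Then $\zeta_1=\zeta_4=0$, $r_i^{-2}\le\bar a_i\le|e_i|$ and $\sum|e_i|=2\sum\bar a_i$. We have
$$\chi_1=\frac\theta{d_{13}}-\frac{1-\theta}d,\qquad\chi_2=\frac\theta{d_{24}},\qquad\chi_3=-\frac\theta{d_{13}},\qquad\chi_4=\frac{1-\theta}d-\frac\theta{d_{24}},$$
so that $|\chi_i|\le1/r_i$ and $\chi_{ii}+\chi_i^2\le2\theta/r_i^2$. The conditions $Z_i=0$ read $p_i-\lambda q_i=\eta\chi_i$. Hence
\begin{equation}\label{pq}
|p_i+\zeta_i|\le\eta/r_i,\qquad|\lambda q_i+\zeta_i|\le\eta/r_i .
\end{equation}
Let us insert these conditions in the second identity of \eqref{dd2}, that is, in $P(1+d_{1j}p_j)=Q(1-d_{j4}q_j)$. We find
$$(\lambda Pd_{12}+Qd_{24})\,\zeta_2=\lambda(P-Q)-\theta\eta Q,\qquad(\lambda Pd_{13}+Qd_{34})\,\zeta_3=\lambda(P-Q)-\theta\eta\lambda P .$$
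The coefficient of $\zeta_j$ equals $PQd\,\ell_j$. Since $Z\ge0$, we have $P/Q\ge e^\psi\ge1+\eta$, and so $1-Q/P\ge\eta-\eta^2$. It follows that
\begin{equation}\label{zeta}
0<(1-\theta-\eta)\,\frac{\eta\,\ell_4}{\ell_j\,d}\le\zeta_j\le\frac1{d_{1j}},\qquad j=2,3 .
\end{equation}
For $j=2,3$ set $k_j:=s_j-s_j'=1/d_{1j}+1/d_{j4}$. Then
\begin{equation}\label{k}
\zeta_j\le k_j,\qquad1/r_j\le k_j,\qquad k_j/d\le|e_j| .
\end{equation}

\emph{Step 2: second derivatives in the $t_i$.} We have $Z_{ii}=p_{ii}-\lambda q_{ii}-\eta\chi_{ii}-\psi''\sigma_i^2$. By \eqref{dd1},
\begin{equation}\label{Zii}
\tfrac12Z_{ii}=e_i(\ell_iw_i-m_i)-E_i,
\end{equation}
where
$$E_i:=s_ip_i-\lambda s_i'q_i+\tfrac12\big(p_i^2-\lambda q_i^2+\eta\chi_{ii}+\psi''\sigma_i^2\big).$$
The definition of $\zeta_i$ gives $s_ip_i-\lambda s_i'q_i=-(s_i-s_i')\zeta_i+\eta\bar s_i\chi_i$. By \eqref{psi} and \eqref{pq},
$$p_i^2-\lambda q_i^2+\psi''\sigma_i^2\le\eta\chi_i^2+C\eta\,(\zeta_i^2+\zeta_i/r_i)+C\eta^2/r_i^2 .$$
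A direct computation shows that $\bar s_i\chi_i=-\theta\bar a_i-\theta/r_i^2$ for $i=2,3$, and $\bar s_i\chi_i=B_i-\theta\bar a_i-\theta/r_i^2$ for $i=1,4$, with
$$B_1:=\frac{1-\theta}d\Big(\frac1{d_{12}}+\frac1{d_{13}}\Big),\qquad B_4:=\frac{1-\theta}d\Big(\frac1{d_{24}}+\frac1{d_{34}}\Big).$$
Using $\chi_{ii}+\chi_i^2\le2\theta/r_i^2$ and \eqref{k}, we obtain
\begin{equation}\label{E23}
E_j\le-(1-C\eta)k_j\zeta_j-\theta\eta\bar a_j+C\eta^2|e_j|,\qquad j=2,3,
\end{equation}
and, for $i=1,4$,
\begin{equation}\label{E}
E_i\le\eta(B_i-\theta\bar a_i)+C\eta^2|e_i| .
\end{equation}
By \eqref{zeta}, \eqref{k} and \eqref{E23}, estimate \eqref{E} holds for $i=2,3$ too, if we put
$$B_j:=-(1-\theta)\frac{\ell_4\,k_j}{\ell_j\,d},\qquad j=2,3 .$$
For all $i$ we have $|B_i|\le C|e_i|$. Since $B_1+B_4=(1-\theta)(k_2+k_3)/d$ and $\ell_1\le\ell_4$,
\begin{equation}\label{B}
\sum_i\ell_iB_i\le0 .
\end{equation}

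\emph{Step 3: the inequality along the line.} Let $X_i:=m_i+\eta(B_i-\theta\bar a_i)/e_i$, so that $|X_i-1|\le C\eta$. From $Z_{ii}\le0$, \eqref{Zii} and \eqref{E} we get $\ell_iw_i\le X_i+C\eta^2$ if $i$ is odd, and $\ell_iw_i\ge X_i-C\eta^2$ if $i$ is even. In both cases
$$e_i\log(\ell_iw_i)\le e_i(m_i-1)+\eta(B_i-\theta\bar a_i)+C\eta^2|e_i| .$$
We multiply by $\ell_i$ and sum over $i$. The function $\ell(m-1)$ is a polynomial of degree two, so $\sum e_i\ell_i(m_i-1)=0$. Also $(\ell\log\ell)'''=-(\ell')^3/\ell^2\le0$, so $\sum e_i\ell_i\log\ell_i\ge0$. Recalling \eqref{B}, for small $\delta$ we conclude that
\begin{equation}\label{line}
\sum_ic_i\log w_i\le-\theta\eta\,\ell_1\sum_i\bar a_i+C\eta^2\sum_i|e_i|\le-c\,\eta\sum_i|c_i| .
\end{equation}

\emph{Step 4: an auxiliary quadratic form.} We claim that
$$R(\tau):=\sum_{i,j}Z_{ij}\tau_i\tau_j-2\sum_ic_iw_i\tau_i^2\ \ge0\qquad\text{if }\tau_1=\tau_3=0 .$$
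Let $r:=d_{24}$. By \eqref{k}--\eqref{E}, for $i=2,4$ the diagonal coefficients of $R$ satisfy
$$R_{ii}=2(|e_i|m_i-E_i)\ge2(1-C\eta)(r^{-2}+\zeta_i^2).$$
The mixed coefficient is $R_{24}=-\lambda q_{24}-\eta\chi_{24}-\psi''\sigma_2\sigma_4$. Here $\chi_{24}=-\theta/r^2$, and $q_{24}=(q_4-q_2)/r-q_2q_4$ by \eqref{dd2}. So \eqref{pq} gives
$$|R_{24}|\le(1+C\eta)\frac{\zeta_2}r+\frac{C\eta}{r^2}\le\frac{1+C\eta}r\,(r^{-2}+\zeta_2^2)^{1/2}.$$
Hence $R_{24}^2\le R_{22}R_{44}$ for small $\delta$, which proves the claim.

\smallskip
\emph{Step 5: the transversal directions.} Subtracting the same linear function from all the $\Phi_i$ does not change $Z$, so we may assume that $y_1=0$. Since $\Phi_1=\Phi_3$ is strictly convex, $\langle y_3,h\rangle>0$. Thus $\R^n=E\oplus\R h$, where $E:=y_3^\perp$. For $u\in E$, \eqref{first} gives
$$c_2\langle y_2,u\rangle+c_4\langle y_4,u\rangle=0=c_2t_2\langle y_2,u\rangle+c_4t_4\langle y_4,u\rangle .$$
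So all the $y_i$ are orthogonal to $E$.

Let $u,v\in E$, $\tau\in\R^4$, and consider the curve $s\mapsto(x+su,h+sv,t+s\tau)$. Along it, the $i$-th point is $x_i+s(u+t_iv+\tau_ih)+s^2\tau_iv$. At $s=0$, the first and second derivatives of the value of $\Phi_i$ at this point are $\tau_i\langle y_i,h\rangle$ and $A_i[u+t_iv+\tau_ih]$. By the chain rule, the second derivative of $Z$ is $2\sum c_iA_i[u+t_iv+\tau_ih]$ plus a term that does not depend on $u$, $v$. The choice $u=v=0$ identifies this term as $R(\tau)$. Therefore
\begin{equation}\label{second}
2\sum_ic_iA_i[u+t_iv+\tau_ih]+R(\tau)\le0 .
\end{equation}
Define positive definite forms in $E$ by $S_i[u]:=\min_{s\in\R}A_i[u+sh]$. Given $u$, $v$, take $\tau_1=\tau_3=0$, and for $i=2,4$ choose $\tau_i$ so that $A_i[u+t_iv+\tau_ih]=S_i[u+t_iv]$. Since $c_1,c_3>0$, inequality \eqref{second} and Step 4 yield $\sum c_iS_i[u+t_iv]\le0$. By Lemma \ref{Le:det}, $\sum c_i\log\det S_i\le0$.

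The $S_i$ are Schur complements, so $\det A_i=\Gamma\,w_i\det S_i$, where $\Gamma>0$ depends on $E$ and $h$ but not on $i$. As $\sum c_i=0$, we get $\sum c_i\log\det A_i\le\sum c_i\log w_i$. Now \eqref{key} follows from \eqref{line}.
\end{proof}

By \eqref{balance}, affine functions of $(x,\nabla\Phi(x))$ do not contribute to the left-hand side of \eqref{key}. This allows us to treat right-hand sides like the one of \eqref{MA}, where $V$ and $W$ have unbounded gradients.

\begin{Theorem}\label{Th:apriori}
Let $\alpha\in(0,1)$ and $1\le\Lambda\le\Lambda_0$. Let $\Phi\in C^2(\R^n)$ satisfy $\Lambda^{-1}I\le D^2\Phi\le\Lambda I$, and set $F:=\log\det D^2\Phi$. Assume that there are maps $u,v:\R^n\to\R^n$, with $\sup_x|v(x)|/(1+|x|)<+\infty$, such that
\begin{equation}\label{hyp}
\big|F(x')-F(x)-\langle u(x),x'-x\rangle-\langle v(x),\nabla\Phi(x')-\nabla\Phi(x)\rangle\big|\le M|x'-x|^\alpha
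\end{equation}
whenever $|x'-x|\le1$. Then
$$[D^2\Phi]_\alpha\le C\,(M+\log\Lambda),$$
where $C$ depends only on $\alpha$ and $\Lambda_0$.
\end{Theorem}
\begin{proof}
We may assume that $M>0$. Let $\delta$, $c$ be given by Lemma \ref{Le:key} for $\alpha$ and $\Lambda_0$, and set
$$c_0:=\Lambda_0^{-1-2/\delta},\qquad K:=\frac2{c_0}\Big(\frac Mc+\log\Lambda\Big).$$
Consider the function $Z$ in \eqref{Z}, with
$$\Phi_1=\Phi_3=\Phi,\qquad\Phi_2=\Phi_4=\Phi+\eps\varrho,\qquad\varrho(x):=1+\log(1+|x|^2).$$
We claim that $Z<0$ wherever it is defined, if $\eps$ is small.

Normalize the parametrization by $|h|=1$, $t_2=0$. Then $P^0,Q^0\in[\Lambda^{-1},\Lambda]$, and
$$P=P^0-\frac{2\eps\varrho(x_2)}{d_{12}d_{23}},\qquad Q=Q^0+\frac{2\eps\varrho(x_2)}{d_{23}d_{24}}+\frac{2\eps\varrho(x_4)}{d_{24}d_{34}} .$$
On the set $\{Z\ge0\}$ we have $\Lambda^{-1}\le Q\le P\le\Lambda$ and $\psi\le2\log\Lambda$. Since $e^\chi\ge d^\alpha$, \eqref{psi} gives
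\begin{equation}\label{eta}
c_0Kd^\alpha\le\eta\le2\log\Lambda .
\end{equation}
Hence $d\le1$. The formulae for $P$ and $Q$ now show that $d_{12},d_{23},d_{34}\ge2\eps/\Lambda$ and $\varrho(x_2)\le\Lambda/(2\eps)$. So the set $\{Z\ge0\}$ is compact. If it is not empty, $Z$ attains its maximum. Since $Z$ does not depend on the parametrization, this is also a maximum without the normalization, and Lemma \ref{Le:key} applies.

Let $O(\eps)$ denote quantities bounded by $\eps$ times a constant, which may depend on $n$, $\Lambda$, $v$ but not on the point. Since $D^2\varrho$ and $(1+|x|)\nabla\varrho(x)$ are bounded, and $d\le1$, we have
$$\log\det A_i=F(x_i)+O(\eps),\qquad\langle v(x_1),y_i-\nabla\Phi(x_i)\rangle=O(\eps).$$
We use \eqref{hyp} with $x=x_1$, $x'=x_i$, together with \eqref{balance}, and get
$$\sum_ic_i\log\det A_i\ge-(Md^\alpha+O(\eps))\sum_i|c_i| .$$
Comparing with \eqref{key} and \eqref{eta}, we find $2Md^\alpha\le cc_0Kd^\alpha\le Md^\alpha+O(\eps)$. As $d\ge2\eps/\Lambda$ and $\alpha<1$, this is impossible for small $\eps$. The claim is proved.

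Letting $\eps\to0$ we obtain $P^0-Q^0\le\Lambda\log(P^0/Q^0)\le\Lambda^2Ke^\chi$ for $|h|=1$. Take equally spaced points, and set $S(x,h):=\Phi(x+2h)-2\Phi(x+h)+\Phi(x)$. Using both orientations of the line, we get
$$|S(x+h,h)-S(x,h)|\le N|h|^{2+\alpha},\qquad x,h\in\R^n,\qquad N:=3\Lambda^2K .$$

The conclusion is classical, and we recall the argument to show that its constants depend only on $\alpha$. The identity $S(x,2h)=S(x,h)+2S(x+h,h)+S(x+2h,h)$ gives $|S(x,2h)-4S(x,h)|\le4N|h|^{2+\alpha}$. Summing over dyadic scales, we obtain $|S(x,h)-D^2\Phi(x)[h]|\le CN|h|^{2+\alpha}$. If $r_x(h)$ is the remainder of the second order Taylor formula at $x$, the left-hand side equals $|r_x(2h)-2r_x(h)|$. A second dyadic sum gives $|r_x(h)|\le CN|h|^{2+\alpha}$. So the Taylor polynomials at $x$ and $x'$ differ by at most $CN|x-x'|^{2+\alpha}$ in the ball of center $x$ and radius $|x-x'|$. Taking second differences centered at $x$, we get $\|D^2\Phi(x)-D^2\Phi(x')\|\le CN|x-x'|^\alpha$.
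\end{proof}

Estimate \eqref{EK} follows by applying the theorem to $R^{-2}\Phi(R\,\cdot)$, with $u=v=0$, and letting $R\to+\infty$.

\begin{Theorem}\label{Th:Rn}
Let $\alpha\in(0,1)$, $\kappa\ge1$, $M>0$. Let $e^{-V}$, $e^{-W}$ be probability densities in $\R^n$, with $V=V_0+f$, $W=W_0+g$, where $V_0,W_0\in C^2(\R^n)$ and
$$\kappa^{-1}I\le D^2V_0\le\kappa I,\qquad\kappa^{-1}I\le D^2W_0\le\kappa I,\qquad[f]_{\alpha,1}\le M,\quad[g]_{\alpha,1}\le M .$$
Then the Brenier potential from $e^{-V}dx$ to $e^{-W}dy$ satisfies
$$C^{-1}I\le D^2\Phi\le CI,\qquad[D^2\Phi]_\alpha\le C .$$
If $V_0=W_0=|\cdot|^2/2$, then $\varphi:=\Phi-|\cdot|^2/2$ satisfies
\begin{equation}\label{gauss}
\|\nabla\varphi\|_\infty+\|D^2\varphi\|_\infty+[D^2\varphi]_\alpha\le CM .
\end{equation}
The constant $C$ depends only on $\alpha$, $\kappa$, $M$, and it is nondecreasing in $M$.
\end{Theorem}
\begin{proof}
We know that $\Phi\in C^2(\R^n)$ and that \eqref{MA} holds. The function $\Phi(\cdot/\sqrt\kappa)$ is the Brenier potential for the data $V(\cdot/\sqrt\kappa)$, $W(\sqrt\kappa\,\cdot)$, after normalization. These data satisfy the assumptions of Proposition \ref{Pr:C11}, with $\omega(r)=(r+r^\alpha)/2$ and with $2\sqrt\kappa M$ in place of $M$. The same argument applies to $\Phi^*$. So $\Lambda^{-1}I\le D^2\Phi\le\Lambda I$, with $\Lambda=\Lambda(\alpha,\kappa,M)$.

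By \eqref{MA}, condition \eqref{hyp} holds with $u=-\nabla V_0$, $v=\nabla W_0(\nabla\Phi)$ and constant $\kappa\Lambda^2+3\Lambda M$. Theorem \ref{Th:apriori} gives the first statement.

In the Gaussian case we take $\kappa=1$, and Proposition \ref{Pr:C11} gives $\Lambda-1\le CM$. This bounds $D^2\varphi$. The contribution of $V_0$, $W_0$ to the left-hand side of \eqref{hyp} is now
$$\tfrac12\big|\,|\nabla\Phi(x')-\nabla\Phi(x)|^2-|x'-x|^2\big|\le\tfrac12(\Lambda^2-1)|x'-x|^2 .$$
So \eqref{hyp} holds with constant $CM$, and $[D^2\varphi]_\alpha\le CM$. By Lemma \ref{Le:C0}, $|\varphi(x+z)-\varphi(x)|\le CM$ for $|z|=1$. The bound for $\nabla\varphi$ follows from Taylor's formula.
\end{proof}

The exponent $\alpha$ cannot be improved, as one reads from \eqref{MA} when $n=1$ and $g$ is constant.

\section{The Schauder theorem in Wiener space}

In this section $X$ is infinite dimensional. We set $\|z\|_H=+\infty$ for $z\in X\setminus H$.

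\begin{Theorem}\label{Th:Wiener}
Let $\alpha\in(0,1)$. Let $f,g:X\to\R$ be bounded Borel functions with $[f]_\alpha,[g]_\alpha\le M$, such that $\mu=e^{-f}\gamma$ and $\nu=e^{-g}\gamma$ are probability measures. There is a Borel function $\varphi\in W^{2,2}(X,\gamma)$ with the following properties.
\begin{itemize}
\item[(i)] $\varphi$ is twice differentiable along $H$ at every point, and \eqref{main} holds with $C=C(\alpha,M)$ nondecreasing in $M$.
\item[(ii)] $T:=I+\nabla_H\varphi$ is a bijection of $X$ and $T_\#\mu=\nu$. The measure $(I,T)_\#\mu$ is the unique minimizer of $\int\|y-x\|_H^2\,\Pi(dx,dy)$ among the probability measures $\Pi$ with marginals $\mu$, $\nu$.
\item[(iii)] Equation \eqref{MAW} holds $\gamma$-a.e.
\item[(iv)] If $f$, $g$ are also H\"older continuous with respect to the norm of $X$, with any exponent, then $\varphi$ can be chosen so that $\varphi$, $\nabla_H\varphi$, $D^2_H\varphi$ are uniformly continuous in $X$.
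\end{itemize}
\end{Theorem}
\begin{proof}
We orthonormalize in $L^2(X,\gamma)$ a sequence in $X^*$ that separates the points of $X$. This gives an orthonormal basis $(h_j)$ of $H$ whose associated functionals $\hat h_j$ belong to $X^*$ and separate points. Let $\pi_nx:=\sum_{j\le n}\hat h_j(x)h_j$, and identify $H_n:=\pi_nX$ with $\R^n$. Then $\pi_nx\to x$ for a.e. $x$ (\cite[Sect. 3.5]{Bo}). The density of $(\pi_n)_\#\mu$ with respect to the standard Gaussian measure is
$$e^{-f_n(z)}:=\int_Xe^{-f(z+x-\pi_nx)}\gamma(dx),\qquad z\in H_n,$$
and $g_n$ is defined in the same way. Clearly $[f_n]_\alpha,[g_n]_\alpha\le M$.

Let $\Phi_n=|\cdot|^2/2+\varphi_n$ be the Brenier potential from $(\pi_n)_\#\mu$ to $(\pi_n)_\#\nu$, where $\varphi_n$ has zero Gaussian mean. By Theorem \ref{Th:Rn}, $\varphi_n$ satisfies \eqref{gauss} and $\Lambda^{-1}I\le D^2\Phi_n\le\Lambda I$, with constants independent of $n$. From now on we regard $f_n$, $g_n$, $\varphi_n$ as functions on $X$, by composition with $\pi_n$, and we set $T_n:=I+\nabla_H\varphi_n$. By martingale convergence, $f_n\to f$ and $g_n\to g$ boundedly a.e.

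\smallskip
\emph{Convergence of the maps.} Since $D^2\Phi_n\le\Lambda I$,
$$\Phi_n(z)+\Phi_n^*(z')-\langle z,z'\rangle\ge\frac1{2\Lambda}|z'-\nabla\Phi_n(z)|^2,\qquad z,z'\in H_n .$$
The left-hand side vanishes on the graph of $\nabla\Phi_n$, and it differs from $|z-z'|^2/2$ by a function of $z$ plus a function of $z'$. Let $\Pi$ be a probability measure in $X\times X$ with first marginal $\mu$, whose second marginal has the same image as $\nu$ under $\pi_n$. We integrate the above inequality at $(z,z')=(\pi_nx,\pi_ny)$ and add the components orthogonal to $H_n$. This yields
\begin{equation}\label{stab}
\int\|y-T_nx\|_H^2\,d\Pi\le\Lambda\Big(\int\|y-x\|_H^2\,d\Pi-I_n\Big),\qquad I_n:=\int\|\nabla_H\varphi_n\|_H^2\,d\mu .
\end{equation}
For $\Pi=(I,T_k)_\#\mu$ with $k\ge n$ we get $\int\|\nabla_H\varphi_k-\nabla_H\varphi_n\|_H^2\,d\mu\le\Lambda(I_k-I_n)$. So the bounded sequence $(I_n)$ increases to a limit $I_\infty$, and $(\nabla_H\varphi_n)$ converges in $L^2(X,\gamma;H)$. By the Poincar\'e inequality, $\varphi_n$ converges to some $\varphi$ in $W^{1,2}(X,\gamma)$.

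Since $(\pi_nT_k)_\#\mu=(\pi_n)_\#\nu$ for $k\ge n$, the map $T=I+\nabla_H\varphi$ carries $\mu$ to $\nu$. Its cost is $I_\infty$. Letting $n\to\infty$ in \eqref{stab} shows that every other measure with marginals $\mu$, $\nu$ has a larger cost.

\smallskip
\emph{Proof of (i) and (ii).} The bounds \eqref{main} are stable under pointwise convergence of functions on $H$. Indeed, by the Ascoli-Arzel\`a theorem the convergence holds in $C^2_{loc}$ on every finite dimensional subspace. So gradients and Hessians converge weakly at each point. The bounds, and the uniform estimates of the Taylor remainders of the functions and of their gradients, then pass to the limit.

We pass to a subsequence such that $\varphi_n\to\varphi$ a.e. Let $X_0$ be the set of $x$ such that $\varphi_n(x+h)$ converges for every $h\in H$. Since the $\varphi_n$ are uniformly Lipschitz along $H$, it is enough to test a countable dense set of $h$. So $X_0$ is a Borel set, $X_0+H=X_0$, and $\gamma(X_0)=1$ by the Cameron-Martin theorem. We define $\varphi$ as $\lim\varphi_n$ in $X_0$ and as $0$ elsewhere. Then (i) holds, and the pointwise derivatives are weak limits of those of $\varphi_n$ in $X_0$. For every $x$, the map $h\mapsto h+\nabla_H\varphi(x+h)$ is Lipschitz and strongly monotone in $H$. So $T$ maps $x+H$ bijectively onto itself, which completes the proof of (ii).

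\smallskip
\emph{Proof of (iii).} Denote by $\mathcal J(\varphi)$ the left-hand side of \eqref{MAW}. Equation \eqref{MA} for $\Phi_n$ reads
\begin{equation}\label{MAn}
\mathcal J(\varphi_n)=g_n\circ T_n-f_n .
\end{equation}
On the convex set of symmetric Hilbert-Schmidt operators $A$ with $\Lambda^{-1}I\le I+A\le\Lambda I$, the function $-\log\det_2(I+A)$ is convex, continuous, and comparable to the squared Hilbert-Schmidt norm. Integrating \eqref{MAn} and using $\int\mathcal L\varphi_n\,d\gamma=0$, we see that $(\varphi_n)$ is bounded in $W^{2,2}(X,\gamma)$. So it converges weakly to $\varphi$ in this space, and the Sobolev derivatives of $\varphi$ agree a.e. with the pointwise ones.

We have $|g_n\circ T_n-g_n\circ T|\le M\|T_n-T\|_H^\alpha$, and $g_n\circ T\to g\circ T$ a.e. because $T_\#\mu=\nu$. So the right-hand side of \eqref{MAn} converges to $g\circ T-f$ in $L^2(X,\gamma)$. We integrate \eqref{MAn} over an arbitrary Borel set and use the weak lower semicontinuity of convex integrals. This gives
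\begin{equation}\label{sub}
\mathcal J(\varphi)-g\circ T\ge-f\qquad\text{a.e.}
\end{equation}
Now let $\psi_n(x):=\int_X\varphi(\pi_nx+x'-\pi_nx')\,\gamma(dx')$. These conditional expectations converge strongly to $\varphi$ in $W^{2,2}(X,\gamma)$ (\cite[Sect. 5.4]{Bo}), and they satisfy the same bounds as $\varphi$. Thus $I+\nabla\psi_n$ is a diffeomorphism of $H_n$, and the change of variables formula gives
$$\int_X\exp\big(\mathcal J(\psi_n)-g_n(x+\nabla_H\psi_n)\big)\,d\gamma=1 .$$
The exponent converges in measure to $\mathcal J(\varphi)-g\circ T$. By Fatou's lemma, $\int\exp(\mathcal J(\varphi)-g\circ T)\,d\gamma\le1=\int e^{-f}d\gamma$. So equality holds a.e. in \eqref{sub}.

\smallskip
\emph{Proof of (iv).} If $f$, $g$ are $\beta$-H\"older continuous in $X$, so are $f_n$, $g_n$ in $(H_n,\|\cdot\|_X)$, with the same constants. Lemma \ref{Le:C0} with $\omega(r)=r^\beta$ gives $|\varphi_n(x)-\varphi_n(x')|\le C'\|\pi_nx-\pi_nx'\|_X^\beta$, with $C'$ independent of $n$. So $\varphi$ is $\beta$-H\"older continuous in $\{x\in X_0:\pi_nx\to x\}$. This set has full measure, hence it is dense, and it is invariant under translations in $H$. We replace $\varphi$ by its continuous extension from this set. Statements (i)--(iii) remain true, by the stability of \eqref{main}.

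For $x,x'\in X$, the function $u(h):=\varphi(x+h)-\varphi(x'+h)$ on $H$ satisfies $\|u\|_\infty\le C'\|x-x'\|_X^\beta$ and $[D^2u]_\alpha\le2CM$. By Taylor's formula,
$$\|\nabla u(0)\|_H+\|D^2u(0)\|\le C''\big(r^{-2}\|x-x'\|_X^\beta+r^\alpha\big),\qquad0<r\le1 .$$
This proves the uniform continuity of $\nabla_H\varphi$ and $D^2_H\varphi$.
\end{proof}

\section{Bibliographical remarks and open questions}\label{biblio}

Schauder theorems for linear equations in infinitely many variables go back to Cannarsa and Da Prato \cite{CDP}; see \cite{CL} for further references. In finite dimension, the H\"older continuity of the Hessian for the Monge-Amp\`ere equation rests on the work of Calabi \cite{Cal}, Evans \cite{Ev}, Krylov \cite{Kr} and Caffarelli \cite{Ca90}. Klartag and Kolesnikov \cite{KK} adapted Calabi's computation to optimal transport and obtained a dimension-free estimate of third order. That approach differentiates the equation three times, so it requires smooth data. We do not know of an earlier dimension-free modulus of continuity for $D^2\Phi$ under H\"older, or even Lipschitz, assumptions on $f$ and $g$. The results of \cite{BK,FN} in Wiener space are integral estimates, for data with Sobolev derivatives.

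Proposition \ref{Pr:C11} belongs to the line of work begun in \cite{Ca00}, from which we took the use of second differences and the truncation of the target. Compactly supported perturbations were treated in \cite{CFJ}. Gozlan and Sylvestre \cite{GS} work with non-symmetric second differences and general moduli of smoothness and convexity. Their modulus of smoothness is infinite for a perturbation such as $-|x_1|^\alpha$. For log-Lipschitz perturbations, Fathi, Mikulincer and Shenfeld \cite{FMS} proved a dimension-free Lipschitz bound for the Langevin transport map and conjectured it for the Brenier map. The solution of that conjecture in \cite{Gw} has a much better constant than ours: its logarithm grows quadratically in the Lipschitz constant of the perturbation, which is the optimal order.

Reducing a regularity estimate to one variable by a maximum principle for a function of several points is a familiar idea in the case of two points; see \cite{IL,AC}. Lemma \ref{Le:det} may be seen as a Gaussian instance of the forward-reverse Brascamp-Lieb inequalities \cite{CoL}, and its proof is the interpolation with change of weights of Stein and Weiss \cite{SW}. Inequality \eqref{stab} follows an argument of Ambrosio reported in \cite{Gi}.

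We leave three questions open. First, the constant of Proposition \ref{Pr:C11} is doubly exponential in a power of $M$, and that of Theorem \ref{Th:Rn} is larger still. We do not know their true growth. Second, we prove that $D^2_H\varphi$ is Hilbert-Schmidt only almost everywhere. If \eqref{main} held in the Hilbert-Schmidt norm, the determinant in \eqref{MAW} would be defined at every point. Third, the linear theorem of \cite{CL} gives derivatives that are continuous in $X$ as soon as the datum is. We obtain this for \eqref{MAW} under the additional assumption of Theorem \ref{Th:Wiener}(iv), and we do not know whether continuity of $f$ and $g$ is enough.

\end{document}
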